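\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Ht}{\mathcal H^2}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\sub}{\mathrel{\widetilde\subset}}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\supp}{supp}

\title[Closed cracks in finite elasticity]{Quasistatic growth of closed cracks\\ in three-dimensional finite elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
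\begin{abstract}
We prove that the Francfort--Marigo model of brittle crack growth has strong solutions in three-dimensional finite elasticity: at every time the crack is a compact set and the deformation is a Sobolev function on its complement. Nothing is assumed on the path or on the topology of the crack. The bulk energy is quasiconvex and may be frame indifferent; the main hypothesis concerns only its behaviour at large strains. We also prove that the time-discrete cracks converge in the Hausdorff metric.
\end{abstract}
\maketitle

{\small\noindent{\bf Keywords:} brittle fracture, quasistatic evolution, strong solutions, quasiconvexity, free-discontinuity problems, capacity.

\smallskip\noindent{\bf 2020 Mathematics Subject Classification:} 74R10, 49Q20, 49N60, 74B20, 35R35.}

\section{INTRODUCTION}

This paper gives an existence theorem, with closed cracks and in dimension three, for the variational model of brittle fracture of Francfort and Marigo \cite{FM}. In that model a crack is a closed set, and the sound part of the body is an open set on which the usual equations of elasticity make sense. In finite elasticity the existence of an evolution was proved by Dal Maso, Francfort, and Toader \cite{DFT} in a weaker sense. Their cracks are only rectifiable, and they point out that closedness may be lost. As far as their theorem is concerned, the crack could be dense in the body.

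Let us recall the model. The body occupies a bounded open set $\Om\subset\R^3$. At time $t$ the energy of a crack $\Ga\subset\overline\Om$ and of a deformation $u$, whose jumps lie in $\Ga$, is
$$
\int_{\Om\setminus\Ga}W(x,\nabla u)\,dx-\int_{\Om\setminus\Ga}F(t,x,u)\,dx+\int_\Ga\kappa(x,\nu_\Ga)\,d\Ht .
$$
Here $W$ is quasiconvex with polynomial growth, $F$ is the potential of the body forces, and $\kappa$ is the toughness. A deformation $\psi(t)$ is prescribed on the uncracked part of the Dirichlet boundary. A quasistatic evolution is defined by three requirements:
\begin{itemize}
\item[(a)] at each time no configuration with a larger crack has less energy;
\item[(b)] the crack increases with time;
\item[(c)] the variation of the energy is accounted for by the work of the loads.
\end{itemize}

Our main result (Theorem~\ref{main}) is that the cracks constructed in \cite{DFT} coincide at every time, up to $\Ht$-negligible sets, with compact sets. The problem therefore has a solution in its original formulation. We also obtain a lower bound for the area of the crack in small balls, independent of the time step, and we deduce that the discrete cracks converge in the Hausdorff metric (Theorem~\ref{conv}).

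Apart from some smoothness of the data, we add one hypothesis to those of \cite{DFT}. It says that, at large strains, the uncracked material has no equilibrium as singular as a crack front. The known proofs of closedness for the static problem rest on a property of this kind. It holds when the leading term of $W$ at infinity is uniformly convex, and this allows frame indifferent polyconvex energies as well as the relaxed Saint Venant--Kirchhoff energy (see Section~\ref{app}). As in \cite{DFT}, the constraint $\det\nabla u>0$ is not imposed. The result concerns the evolutions obtained by time discretization; we do not know whether it holds for all evolutions satisfying (a)--(c).

For the static problem, closedness was proved by De Giorgi, Carriero, and Leaci \cite{DCL}. Their theorem has been extended to many other energies, for instance in \cite{CL,FF,BL,CCI}, and in \cite{FLS}, which covers a frame indifferent example. For the evolution problem, the first existence theorems \cite{DT,Ch} are planar, and keep the cracks closed by bounding the number of their connected components. Without this bound, weak solutions were found in \cite{FL,DFT,DL,FS}. The closest result to ours is due to Babadjian and Giacomini \cite{BG}, who obtained closed cracks for a scalar displacement in the plane. We know of no published result of this type in dimension three.

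The role of the dimension can be seen as follows. Suppose that the crack has small measure $m$ in the unit ball. In the plane some circle misses it, and this is exploited in \cite{BG}. In space the crack may be a tube of width $m$. To remove it from a smaller ball one has to cut across the tube, at a cost $m^2$. So minimality allows the crack to grow by $m^2$ at each time step, and the number of steps tends to infinity. Since the energy is not convex, we have no control on the variation of the deformation in time.

The proof has three parts. First we show that the time steps can be grouped into blocks of duration $\Delta$, each of which behaves like a single minimization, with errors whose sum is at most $C\Delta$ (Lemma~\ref{defect}). This bounds the growth of the tube by $m^2/\Delta+\Delta$, which just fails to be smaller than $m$.

Then we measure the crack by the least perimeter of a set containing it, instead of by its area. We prove that in one block this capacity grows by at most $m^{2+\gamma}$, with $\gamma>0$, apart from the error above (Lemma~\ref{hull}). The reason is that a long thin tube transmits little force. The part of it that is still well attached to the surrounding material stores little energy (Proposition~\ref{flat}), and cracks which appear deeper inside the tube do not increase the capacity.

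Finally we deduce that thin cracks propagate slowly. Except in a family of balls whose radii have a small sum, a thin crack needs a time much larger than $\rho$ to advance by a length $\rho$. Hence it cannot cross a spherical shell in the time available (Proposition~\ref{elim}).

\section{FUNCTIONS OF BOUNDED VARIATION AND SETS OF FINITE PERIMETER}

We write $|E|$ for the Lebesgue measure of $E\subset\R^3$, and $E\sub E'$ if $\Ht(E\setminus E')=0$. The open ball with centre $x$ and radius $\rho$ is $B_\rho(x)$, and $B_\rho:=B_\rho(0)$. If $B$ is a ball, $\tau B$ is the concentric ball whose radius is multiplied by $\tau$. The exponent $p>1$ is fixed, and $p':=p/(p-1)$.

If $H$ has finite perimeter, $\partial^*H$ is its essential boundary, $H^0$ is the set of points where $H$ has density zero, and $H^+:=\R^3\setminus H^0$. We refer to \cite{AFP} for these notions and for the space $GSBV$. As in \cite{DFT}, $GSBV^p$ is the vector space of the functions $w\in GSBV$ with $\nabla w\in L^p$ whose jump set $S(w)$ has finite $\Ht$ measure. We need the following results of Ambrosio and Kristensen (see \cite[Theorems 2.7 and 2.8, Lemma 2.5]{DFT}).

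\begin{theorem}\label{amb}
Let $w_n\in GSBV^p(B_1;\R^3)$, with $\|w_n\|_1+\|\nabla w_n\|_p$ bounded and $\Ht(S(w_n))\to0$. Then a subsequence converges a.e.\ to some $h\in W^{1,p}(B_1;\R^3)$. Along it, $\int_VW_0(\nabla h)\le\liminf_n\int_VW_0(\nabla w_n)$ for every open set $V\subset B_1$ and every quasiconvex function $W_0(\xi)$ comparable with $|\xi|^p$.
\end{theorem}

For a scalar function $f\in GSBV^p$ and a Borel function $\phi\ge0$, the coarea formula reads
\begin{equation}\label{coarea}
\int_\R\int_{\partial^*\{f>s\}\setminus S(f)}\phi\,d\Ht\,ds=\int\phi\,|\nabla f|\,dx .
\end{equation}
The approximate limit of $f$ equals $s$ on $\partial^*\{f>s\}\setminus S(f)$. Minkowski's inequality gives, for every measurable $g\ge0$,
\begin{equation}\label{mink}
\|g^p\|_{3/2}\le p\int_0^\infty s^{p-1}|\{g>s\}|^{2/3}\,ds .
\end{equation}
We fix a Lipschitz function $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

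\section{FORMULATION OF THE PROBLEM}\label{form}

We use the setting of \cite{DFT} in dimension three, for a body which is brittle everywhere and carries no surface forces. The letters $a$ and $A$ denote positive constants.

\subsection{The body and its cracks}
Let $\Om\subset\R^3$ be a bounded open set with Lipschitz boundary, and let $\partial_N\Om\subset\partial\Om$ be closed. We assume that the Dirichlet part $\partial_D\Om:=\partial\Om\setminus\partial_N\Om$ is of class $C^1$. The toughness $\kappa\colon\R^3\times\R^3\to\R$ is lower semicontinuous, is a norm in the second variable, and satisfies $a|\nu|\le\kappa(x,\nu)\le A|\nu|$. For a rectifiable set $\Ga$ with unit normal $\nu_\Ga$ we put
$$
\K(\Ga):=\int_\Ga\kappa(x,\nu_\Ga)\,d\Ht .
$$
A \emph{crack} is a rectifiable set $\Ga\subset\overline\Om$ of finite measure which contains $\partial_N\Om$. Including $\partial_N\Om$ in all cracks changes the energy of \cite{DFT} only by a constant.

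\subsection{The bulk energy}
The Carath\'eodory function $W\colon\Om\times\mathbb M^{3\times3}\to\R$ satisfies the following conditions.
\begin{itemize}
\item[(W1)] $W(x,\cdot)$ is quasiconvex and $C^1$, and $a|\xi|^p-A\le W(x,\xi)\le A(1+|\xi|^p)$.
\item[(W2)] $W(x,\xi+\eta)+W(x,\xi-\eta)-2W(x,\xi)\le A(1+|\xi|^p)|\eta|^2$ for $|\eta|\le1$.
\item[(W3)] There is a continuous function $W_\infty$ on $\overline\Om\times\mathbb M^{3\times3}$, positively $p$-homogeneous in $\xi$, such that $W-W_\infty=o(|\xi|^p)$ as $|\xi|\to\infty$, uniformly in $x$.
\item[(W4)] There is $\alpha\in(0,1/2)$ with the following property. Let $x_0\in\overline\Om$, and let $\Pi$ be $\R^3$ or an open half-space. Suppose that $h\in W^{1,p}(B_1;\R^3)$ vanishes outside $\Pi$, and minimizes $\int_{B_1}W_\infty(x_0,\nabla h)$ among the functions which vanish outside $\Pi$ and agree with $h$ near $\partial B_1$. Then
$$
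\int_{B_\rho}|\nabla h|^p\le A\rho^{2+2\alpha}\int_{B_1}|\nabla h|^p\qquad\text{for }0<\rho<1 .
$$
\end{itemize}
Condition (W1) implies $|\partial_\xi W|\le C(1+|\xi|^{p-1})$. By (W1) and (W3), the function $W_\infty(x,\cdot)$ is quasiconvex and comparable with $|\xi|^p$. Examples are given in Section~\ref{app}.

\subsection{The loads}
The boundary deformation $\psi$ belongs to $C^2([0,T];W^{1,\infty}(\Om;\R^3))$. The potential $F(t,x,z)$ is measurable in $x$ and $C^2$ in $(t,z)$. For some exponents $q>\dot q\ge1$ we assume
\begin{gather*}
a|z|^q-A\le-F\le A(1+|z|^q),\qquad|\partial_zF|\le A(1+|z|^{q-1}),\\
|\partial_tF|\le A(1+|z|^{\dot q}),\qquad|\partial_z\partial_tF|\le A(1+|z|^{\dot q-1}),\qquad|\partial_t^2F|+|\partial_z^2F|\le A(1+|z|^q).
\end{gather*}
All but the last of these bounds come from \cite[Remark 3.3]{DFT}. An example is a bounded smooth dead load with a distant confinement, $F=f(t,x)\cdot z-((|z|-z_0)^+)^3$.

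\subsection{Quasistatic evolutions and the discrete scheme}
We write the deformation as $u=\psi(t)+w$ and extend $w$ by zero. Thus $w$ belongs to
$$
\A:=\{w\in GSBV^p(\R^3;\R^3)\cap L^q(\R^3;\R^3):\ w=0\text{ a.e.\ outside }\Om\},
$$
and the single condition $S(w)\sub\Ga$ says that $u$ jumps only on $\Ga$ and equals $\psi(t)$ on $\partial_D\Om\setminus\Ga$. The elastic energy is
$$
\I(t,w):=\int_\Om\big[W(x,\nabla\psi(t)+\nabla w)-F(t,x,\psi(t)+w)\big]\,dx .
$$
A \emph{quasistatic evolution} is a map $t\mapsto(w(t),\Ga(t))$, where $\Ga(t)$ is a crack, $w(t)\in\A$, and $S(w(t))\sub\Ga(t)$, such that $E(t):=\I(t,w(t))+\K(\Ga(t))$ satisfies
\begin{itemize}
\item[(a)] $E(t)\le\I(t,v)+\K(\Ga(t)\cup S(v))$ for every $t$ and every $v\in\A$;
\item[(b)] $\Ga(s)\sub\Ga(t)$ for $s\le t$;
\item[(c)] $E(t)=E(0)+\int_0^t\partial_t\I(s,w(s))\,ds$ for every $t$.
\end{itemize}

We fix an initial pair $(w_0,K_0)$ which satisfies (a) at $t=0$, and we assume that the crack $K_0$ is compact. It may be empty if $\partial_N\Om$ is. Let $0=t_k^0<\dots<t_k^k=T$ be subdivisions whose mesh tends to zero. Starting from $(w_k^0,\Ga_k^0):=(w_0,K_0)$, let $w_k^i$ be any minimizer in $\A$ of
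\begin{equation}\label{scheme}
v\mapsto\I(t_k^i,v)+\K(\Ga_k^{i-1}\cup S(v)),
\end{equation}
and let $\Ga_k^i:=\Ga_k^{i-1}\cup S(w_k^i)$. Minimizers exist by \cite[Theorem 3.8]{DFT}. We set $w_k(t):=w_k^i$ and $\Ga_k(t):=\Ga_k^i$, where $t_k^i$ is the last subdivision point not exceeding $t$.

\begin{theorem}[\cite{DFT}]\label{weak}
There are a subsequence, not relabelled, and a quasistatic evolution $(w(t),\Ga(t))$ with initial value $(w_0,K_0)$ such that, for every $t\in[0,T]$, the measures $\mu_k^t:=\K(\Ga_k(t)\cap\,\cdot\,)$ converge weakly$^*$ to $\mu^t:=\K(\Ga(t)\cap\,\cdot\,)$.
\end{theorem}

The evolution is built in \cite[Section 7]{DFT}. Its crack is the $\sigma^p$-limit of $\Ga_k(t)$, to which we adjoin the set $K_0$, contained in all discrete cracks. Theorem 4.3 of \cite{DFT}, applied on an arbitrary open set $V$, gives $\mu^t(V)\le\liminf_k\mu_k^t(V)$, and Theorem 8.1 there gives the convergence of the total masses. These two facts imply weak$^*$ convergence.

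We can now state our main result, which is proved in Section~\ref{proofmain}.

\begin{theorem}\label{main}
Let $(w(t),\Ga(t))$ be any evolution as in Theorem~\ref{weak}, and let $K(t):=K_0\cup\supp\mu^t$. Then the sets $K(t)$ are compact, increase with $t$, and satisfy
$$
\Ht\big(K(t)\triangle\Ga(t)\big)=0\qquad\text{for every }t\in[0,T].
$$
Consequently $t\mapsto(w(t),K(t))$ is a quasistatic evolution with compact cracks and initial value $(w_0,K_0)$. The deformation $u(t)=\psi(t)+w(t)$ belongs to $W^{1,p}_{\rm loc}(\Om\setminus K(t);\R^3)$, has gradient in $L^p$, and has trace $\psi(t)$ on $\partial_D\Om\setminus K(t)$.
\end{theorem}

\section{SOME TOOLS}

\subsection{A capacity}
For a bounded set $E\subset\R^3$ we define
$$
\cp(E):=\inf\{\K(\partial^*H):\ H\text{ is bounded, has finite perimeter, and }E\sub H^+\}.
$$
This is a weighted form of the classical $1$-capacity \cite{FZ,CDLP}. It is clearly monotone. In this section the constants depend on $\kappa$ only through $a$ and $A$, so they do not change when $\kappa$ is rescaled.

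\begin{lemma}\label{cap}
The following properties hold.
\begin{itemize}
\item[(a)] $\cp(E\cup E')\le\cp(E)+C\Ht(E')$.
\item[(b)] If $\Ga$ is a crack, then $\liminf_{\rho\to0}\rho^{-2}\cp(\Ga\cap B_\rho(y))>0$ for $\Ht$-a.e.\ $y\in\Ga$.
\item[(c)] Let $0<r_1<r_2$. If $H$ is bounded and $\Ht(\partial^*H)\le m$, then $\Ht(H\cap\partial B_\rho)\le C(r_1,r_2)m^2$ for a set of radii $\rho\in(r_1,r_2)$ of measure at least $(r_2-r_1)/2$.
\item[(d)] If $\cp(E)\le m\le1$, then $\cp(E\cap B_{1/16})+\cp(E\setminus B_{1/8})\le\cp(E)+Cm^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), add to $H$ a covering of $E'$ by open balls. For (b), almost every $y\in\Ga$ lies on a Lipschitz graph $\Sigma$ such that $\Ga\cap\Sigma$ has density one at $y$. The trace inequality on the two sides of $\Sigma$ gives $\Ht(\Sigma\cap H^+)\le C(\Sigma)\Ht(\partial^*H)$ for every bounded $H$, and (b) follows.

In (c) we may assume that $m$ is small. We have $|H|\le Cm^{3/2}$. By slicing, for at least half of the radii the set $H\cap\partial B_\rho$ has area at most $Cm^{3/2}$ and has perimeter at most $Cm$ in the sphere. The isoperimetric inequality on the sphere gives (c).

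For (d), take $H$ optimal for $E$ up to $m^2$, choose $\rho\in(1/16,1/8)$ as in (c), and use the sets $H\cap B_\rho$ and $H\setminus B_\rho$.
\end{proof}

\subsection{A Poincar\'e inequality}
The next lemma is a variant of the Poincar\'e inequality of \cite{DCL}. It uses the gradient only where $w$ is close to a given constant.

\begin{lemma}\label{poinc}
Let $w\in GSBV^p(B_1;\R^3)$, $c\in\R^3$, and $G,\lambda,m\in(0,\infty)$. Assume that $\cp(S(w))\le m$ and
\begin{equation}\label{flatdef}
\int_{B_1\cap\{|w-c|<\lambda\}}|\nabla w|^p\le G,\qquad\big|B_1\cap\{|w-c|^p\le G\}\big|\ge\tfrac12|B_1| .
\end{equation}
Put $f:=\min\{|w-c|,\lambda\}$. Then there is a set $\omega\subset B_1$ such that
$$
S(w)\sub\omega^+,\qquad\Ht(\partial^*\omega)\le Cm,\qquad\int_{B_1\setminus\omega}f^{3p/2}\le CG^{3/2}.
$$
Moreover, for $0<r_1<r_2<1$ the following hold, with constants depending also on $r_1$ and $r_2$.
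\begin{itemize}
\item[(a)] There is a Lipschitz function $\varphi$ with values in $[0,1]$, equal to $1$ on $B_{r_1}$ and to $0$ outside $B_{r_2}$, such that $|\nabla\varphi|\le C$ and $|\omega\cap\{\nabla\varphi\ne0\}|\le Cm^2$.
\item[(b)] If $0<s\le\lambda$, then $\Ht(\partial B_\rho\cap\{|w-c|\ge s\})\le Cm^2+C(G/s^p)^{3/2}$ for a set of radii $\rho\in(r_1,r_2)$ of positive measure.
\end{itemize}
\end{lemma}

\begin{proof}
Take $H$ with $S(w)\sub H^+$ and $\Ht(\partial^*H)\le Cm$. Since intersection with a ball does not increase the perimeter, we may assume $H\subset B_1$. Put
$$
s_*:=G^{1/p},\qquad X_s:=\{f>s\}\setminus H,\qquad\ell(s):=\Ht\big(B_1\cap H^0\cap\partial^*\{f>s\}\setminus S(w)\big).
$$
For $s>s_*$ we have $|X_s|\le|B_1|/2$. The trace and isoperimetric inequalities in the ball then give
$$
|X_s|^{2/3}+\Ht(\partial^*X_s)\le C(m+\ell(s)).
$$
Let $s_0$ be the essential infimum of the levels $s>s_*$ with $\ell(s)\le m$, and let $g:=(\min\{f,s_0\}-s_*)^+1_{B_1\setminus H}$. For a.e.\ $s\in(s_*,s_0)$ we have $|X_s|^{2/3}\le C\ell(s)$. By \eqref{mink}, \eqref{coarea}, and H\"older's inequality,
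$$
\|g^p\|_{3/2}\le C\int g^{p-1}|\nabla f|\le C\|g^p\|_{3/2}^{1/p'}G^{1/p},
$$
so that $\|g^p\|_{3/2}\le CG$. Choose $s_1\in(s_0,s_0+s_*)$ with $\ell(s_1)\le m$ and set $\omega:=H\cup X_{s_1}$. Outside $\omega$ we have $f\le g+2s_*$, which proves the first statement.

Let $J$ be the set of radii given by Lemma~\ref{cap}(c) for $\omega$. For (a) take $\varphi(x):=|J\cap(|x|,r_2)|/|J|$. For (b) use Fubini's theorem on $J$ and the bound $|\{f\ge s\}\setminus\omega|\le C(G/s^p)^{3/2}$.
\end{proof}

When we use (b), we choose $\rho$ so that the functions involved are approximately continuous $\Ht$-a.e.\ on $\partial B_\rho$.

\section{PRELIMINARY RESULTS ON STABLE DEFORMATIONS}

From now on $U$ is a bounded open set with $\overline U\cap K_0=\emptyset$. Constants may depend on $U$ and on the data, but not on $k$ or $t$.

We call $w\in\A$ \emph{stable} if, for some $t\in[0,T]$,
\begin{equation}\label{stable}
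\I(t,w)\le\I(t,v)+\K(S(v)\setminus S(w))\qquad\text{for every }v\in\A .
\end{equation}
All the functions $w_k^i$ are stable.

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
If $w$ is stable, $B$ is a ball of radius $R\le1$, and $s>0$, then
$$
\|\nabla w\|_p+\|w\|_q\le C,\qquad\int_B|\nabla w|^p\le CR^2,\qquad|\{|w|>s\}|\le Ce^{-s/C}.
$$
\end{lemma}

\begin{proof}
For the first two bounds take $v=0$ and $v=w1_{\R^3\setminus B}$ in \eqref{stable}. For the third take $v=w1_{\{|w|\le s\}}$. By the growth of $W$ and $-F$, for a.e.\ $s$ larger than a fixed constant we get
$$
\phi(s):=\int_{\{|w|>s\}}(1+|\nabla w|^p)\le C\Ht\big(\partial^*\{|w|>s\}\setminus S(w)\big).
$$
Then \eqref{coarea} gives $\int_s^\infty\phi\le C\phi(s)$. As $\phi$ is bounded and nonincreasing, it decays exponentially.
\end{proof}

For $B=B_R(y)$ we put $w^B(x):=R^{-1/p'}w(y+Rx)$. Under this change of variables both $\int|\nabla w|^p$ and areas are divided by $R^2$.

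\begin{definition}
Let $G>0$ and $\lambda\in(0,\infty]$. We say that $w\in\A$ is \emph{$(G,\lambda)$-flat in $B$} if $w^B$ satisfies \eqref{flatdef} for some $c\in\R^3$, where we require $c=0$ unless $\frac12B\subset\Om$.
\end{definition}

Flatness is preserved when $G$ increases or $\lambda$ decreases. The requirement on $c$ will ensure that our competitors vanish outside $\Om$.

\begin{remark}\label{body}
Let $w$ be stable and $(G,\lambda)$-flat in $B$, with $R\le1/2$ and $G\le\lambda^p\le R^{1-p}$. Then $|w-R^{1/p'}c|\le1$ on half of $B$, so $R^{1/p'}|c|\le C|\log R|$ by Lemma~\ref{apriori}. Suppose that $v=w$ outside $B$, and that $|v^B-c|\le\lambda$ wherever $v^B\ne w^B$. Then
$$
R^{-2}\int_{\{v\ne w\}}(1+|v|^q)\le CR\,|\log R|^q\le CR^{1/2}.
$$
\end{remark}

\subsection{Decay of the truncated energy}
The next lemma follows the compactness method of \cite{DCL}. Its new feature is the truncation at level $\lambda$. When $\lambda$ is small, the decay continues below the cost $m^2$ of a cut.

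\begin{lemma}\label{decay}
There is $\tau\in(0,1/16)$ such that the following holds for every sufficiently small $\e>0$, with $\theta:=\e^{1/(2p)}$. Let $w$ be stable and $(G,\lambda)$-flat in a ball $B\subset U$ of radius $R\le\e$. Let $m>0$ satisfy $\cp(S(w)\cap B)\le mR^2$, and assume
\begin{equation}\label{hyp}
G\le\e\lambda^p,\qquad\lambda^pm^2\le\e G,\qquad R^{1/2}\le\e G,\qquad\lambda^p\le R^{1-p}.
\end{equation}
Then $w$ is $(\tau^\alpha G,\theta\lambda)$-flat in $\tau B$. If in addition $\lambda^p\ge1/\e$, then $w$ is $(\tau^\alpha G,\infty)$-flat in $\tau B$.
\end{lemma}

\begin{proof}
The number $\tau$ will be fixed in Step 3. Consider a sequence of data, indexed by $n$, which satisfy the hypotheses with $\e_n\to0$. It is enough to prove the conclusions along a subsequence. Let $w_n$ denote the normalized function $G_n^{-1/p}(w^B-c)$ on $B_1$, let $\Om_n$ be the rescaled domain, and put $\Lambda_n:=\lambda_nG_n^{-1/p}$. By \eqref{hyp},
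$$
\theta_n\Lambda_n\to\infty,\qquad\Lambda_n^pm_n^2\to0,\qquad m_n\to0,\qquad R_n^{1/2}/G_n\to0 .
$$
We may assume that the centres converge to a point $x_0\in\overline\Om$, and we put $W_0:=W_\infty(x_0,\cdot)$.

If $B_{1/2}\subset\Om_n$ for all $n$, we set $\Pi:=\R^3$. Otherwise we may assume that this inclusion always fails. Then $w_n=0$ outside $\Om_n$. Since $\partial_D\Om$ is $C^1$, we may also assume that $\Om_n$ converges in $B_1$ to a half-space $\Pi$, with uniform convergence of the boundaries.

\emph{Step 1: compactness.} The number of powers of $2$ in $[\theta_n\Lambda_n,\Lambda_n/2]$ tends to infinity. So we can choose one of them, $s_n$, such that the sets $L_n:=\{|w_n|<s_n\}$ and $L_n':=\{s_n\le|w_n|<2s_n\}$ satisfy
\begin{equation}\label{layer}
\int_{L_n}|\nabla w_n|^p\le1,\qquad\int_{L_n'}|\nabla w_n|^p\to0 .
\end{equation}
Let $\omega_n$ be given by Lemma~\ref{poinc}. Then $|B_1\setminus L_n|\to0$. The functions $\zeta(|w_n|/s_n)w_n1_{B_1\setminus\omega_n}$ are bounded in $L^{3p/2}$ and jump only on $\partial^*\omega_n$. By Theorem~\ref{amb} and \eqref{layer}, a subsequence of $w_n$ converges in measure to some $h\in W^{1,p}(B_1;\R^3)$, with $\|\nabla h\|_p\le1$ and
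\begin{equation}\label{lsc}
\int_{B_\rho}W_0(\nabla h)\le\liminf_n\int_{B_\rho\cap L_n}W_0(\nabla w_n)\qquad\text{for }0<\rho<1 .
\end{equation}
Moreover $h=0$ outside $\Pi$, and the bound in $L^{3p/2}$ gives
\begin{equation}\label{strong}
\int_{(L_n\cup L_n')\setminus\omega_n}|w_n-h|^p\to0 .
\end{equation}
We may assume that $|\nabla w_n|^p1_{L_n}+|\nabla h|^p$ converges weakly$^*$ to a measure $\nu$.

\emph{Step 2: comparison.} Let $h'\in W^{1,p}(B_1;\R^3)$ vanish outside $\Pi$ and agree with $h$ outside $B_{r_1}$, where $r_1<r_2<1/2$. By a small translation towards $\Pi$ and a truncation we find $h_n'\to h'$ in $W^{1,p}(B_{1/2})$, with $|h_n'|\le s_n$ and $h_n'=0$ in $B_{1/2}\setminus\Om_n$. With $\varphi_n$ from Lemma~\ref{poinc}(a), define
$$
v_n:=w_n+\varphi_n\,\zeta(|w_n|/s_n)\,(h_n'-w_n).
$$
Then $S(v_n)\sub S(w_n)$, and $v_n=w_n$ outside $E_n:=B_{r_2}\cap(L_n\cup L_n')$. On $E_n$ we have $|v_n|\le\Lambda_n$ and
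$$
|\nabla v_n|\le C|\nabla w_n|+|\nabla h_n'|+|\nabla\varphi_n|\,|h_n'-w_n| .
$$
The last term tends to zero in $L^p(E_n)$. Outside $\omega_n$ this follows from \eqref{strong}, and on $\omega_n$ the integral of its $p$-th power is at most $Cs_n^pm_n^2\to0$. Since $v_n=h_n'$ on $B_{r_1}\cap L_n$, we deduce from \eqref{layer} that
\begin{equation}\label{upper}
\limsup_n\int_{E_n}W_0(\nabla v_n)\le\int_{B_{r_1}}W_0(\nabla h')+C\nu(\overline B_{r_2}\setminus B_{r_1}),
\end{equation}
with $C$ independent of $r_1$ and $r_2$.

In the original variables $v_n$ gives an element of $\A$. We insert it in \eqref{stable} and divide by $G_nR_n^2$. The original gradients are $(G_n/R_n)^{1/p}$ times the normalized ones, and this factor tends to infinity. Hence (W3) and Remark~\ref{body} yield
\begin{equation}\label{compare}
\int_{E_n}W_0(\nabla w_n)\le(1+o(1))\int_{E_n}W_0(\nabla v_n)+\frac C{G_n}\Ht(S(v_n)\setminus S(w_n))+o(1).
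\end{equation}
Here the surface term vanishes. If $\nu(\partial B_{r_1})=0$, letting $r_2\downarrow r_1$ we obtain
\begin{equation}\label{limsup}
\limsup_n\int_{B_{r_1}\cap L_n}W_0(\nabla w_n)\le\int_{B_{r_1}}W_0(\nabla h') .
\end{equation}

\emph{Step 3: the first conclusion.} By \eqref{lsc} and \eqref{limsup}, $h$ is a minimizer in $B_{1/2}$ in the sense of (W4). Thus $\int_{B_{3\tau}}|\nabla h|^p\le C\tau^{2+2\alpha}$. Taking $h'=h$ and $r_1\in(2\tau,3\tau)$ in \eqref{limsup}, we get
\begin{equation}\label{dec1}
\limsup_n\tau^{-2}\int_{B_\tau\cap L_n}|\nabla w_n|^p\le C\tau^{2\alpha}.
\end{equation}
If $B_{\tau/2}\subset\Om_n$ along a subsequence, let $\bar h$ be the mean of $h$ on $B_\tau$. Otherwise let $\bar h:=0$; in this case $h$ vanishes on a fixed fraction of $B_\tau$. In both cases Poincar\'e's inequality gives
\begin{equation}\label{dec2}
\frac1{|B_\tau|}\int_{B_\tau}\tau^{1-p}|h-\bar h|^p\le C\tau^{2\alpha}.
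\end{equation}
The constants in \eqref{dec1} and \eqref{dec2} depend neither on $\tau$ nor on the sequence, and we fix $\tau$ so that $C\tau^\alpha<1/2$. For large $n$ we then have $\tau^{1-p}|w_n-\bar h|^p\le\tau^\alpha$ on half of $B_\tau$. Moreover $\{|w_n-\bar h|<\tau^{1/p'}\theta_n\Lambda_n\}\subset L_n$. Together with \eqref{dec1}, this is the required flatness in $\tau B$.

\emph{Step 4: the second conclusion.} Assume $\lambda_n^p\ge1/\e_n$. By Lemma~\ref{poinc}(b) and \eqref{hyp} there is $\rho_n\in(\tau,2\tau)$ such that
$$
\frac1{G_n}\Ht(\partial B_{\rho_n}\setminus L_n)\le C\frac{m_n^2}{G_n}+\frac C{G_n}\Big(\frac{G_n}{\theta_n^p\lambda_n^p}\Big)^{3/2}\le C\e_n^2+C\e_n^{1/2}\to0 .
$$
Take the competitor used for \eqref{dec1} and redefine it as $h_n'$ on the whole of $B_{\rho_n}$. Its new jumps lie in $\partial B_{\rho_n}\setminus L_n$. Hence \eqref{upper} and \eqref{compare} hold with $E_n\cup B_{\rho_n}$ in place of $E_n$, and the surface term tends to zero. This gives \eqref{dec1} with $B_\tau$ in place of $B_\tau\cap L_n$.
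\end{proof}

To start the iteration we observe that there is $G_0\ge1$ with the following property: a stable $w$ is $(G_0,\infty)$-flat in every ball $B$ of radius $R\le1$ for which $R^{-2}\cp(S(w)\cap B)$ is small enough. Indeed, set $w^B$ to zero on an almost optimal set $H$. The resulting function has a small jump set, and bounded energy by Lemma~\ref{apriori}. By \eqref{coarea} and the relative isoperimetric inequality, each of its components stays within a bounded distance of its median outside a set of small measure. If $\frac12B\not\subset\Om$, then $w$ vanishes on a fixed fraction of $B$, so the medians are bounded and we can take $c=0$.

We now fix $\e$ so small that Lemma~\ref{decay} applies, that the bound $R^{-2}\cp(S(w)\cap B)\le\e^2$ suffices in the previous observation, and that $\e G_0\le1$ and $\theta^p\le\tau^\alpha$. We set
$$
\delta:=\frac\alpha4,\qquad\sigma:=\frac1{2p'},\qquad m_j:=\e^2\tau^{j\delta}.
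$$

\begin{proposition}\label{flat}
There are $\gamma\in(0,\sigma/2]$, $r_*>0$, and $j_*\in\mathbb N$ with the following property. Let $w$ be stable, $B_{\rho_0}(y)\subset U$, $\rho_0\le r_*$, $\rho_l:=\tau^l\rho_0$, and $j\ge j_*$. Assume that $S(w)\sub\Ga$ and
\begin{equation}\label{small}
\cp(\Ga\cap B_{\rho_l}(y))\le m_l\rho_l^2\qquad\text{for }l=0,\dots,j .
\end{equation}
Then $w$ is $(m_j^{2+\gamma},m_j^{\sigma/p})$-flat in $B_{\rho_j}(y)$, and $\rho_j^{1/2}\le m_j^3$.
\end{proposition}

\begin{proof}
Choose $r_*\le\e^2$ with $\e^{-2}\le r_*^{1-p}$. The numbers $G_l:=G_0\tau^{2l\delta}$, $m=m_l$, $R=\rho_l$, and $\lambda^p=\e^{-2}$ satisfy \eqref{hyp}. By induction, the second conclusion of Lemma~\ref{decay} shows that $w$ is $(G_l,\infty)$-flat in $B_{\rho_l}(y)$ for every $l\le j$.

Let $n$ be the largest integer with $\theta^{pn}\ge m_j^\sigma$. Then $n=c_1j+O(1)$, where $0<c_1\le\sigma\delta/\alpha\le1/8$. For $i=0,\dots,n-1$ we apply the first conclusion of Lemma~\ref{decay} in the ball of radius $\rho_{j-n+i}$, with
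$$
G=\tau^{\alpha i}G_{j-n},\qquad\lambda=\theta^i,\qquad m=m_{j-n}.
$$
The first condition in \eqref{hyp} holds for large $j$, because $G\le Cm_j\le\e m_j^\sigma$. The second follows from $\theta^p\le\tau^\alpha$, the third from $\alpha<1/2$ and $r_*\le\e^2$, and the fourth is trivial. We conclude that $w$ is $(\tau^{\alpha n}G_{j-n},\theta^n)$-flat in $B_{\rho_j}(y)$. Finally,
$$
\tau^{\alpha n}G_{j-n}\le Cm_j^2\,\tau^{\alpha n/2}\le m_j^{2+\gamma}
$$
if $\gamma$ is small and $j$ is large. The last assertion holds for large $j$ because $3\delta<1/2$.
\end{proof}

\section{THE DISCRETE-TIME PROBLEMS}

In this section $k$ is fixed, and we omit it from $t_k^i$, $w_k^i$, and $\Ga_k^i$.

\subsection{Grouping the time steps}
By the growth conditions there is a constant $C_0$ such that, for all $t$ and all $v,w\in\A$,
\begin{equation}\label{C0}
\I(t,v)-\I(t,w)\le\mathcal C(v,w):=C_0\int_{\{v\ne w\}}(1+|v|^q+|\nabla v|^p).
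\end{equation}
For $s\le t$ and an open set $V$ we define the \emph{defect}
$$
d(s,t;V):=\sup_v\big\{\K(\Ga_k(t)\cap V)-\K\big((\Ga_k(s)\cup S(v))\cap V\big)-\mathcal C(v,w_k(t))\big\},
$$
where $v\in\A$ agrees with $w_k(t)$ outside a compact subset of $V$. It measures what could be saved in $V$ if the crack created after time $s$ were allowed to heal. The choice $v=w_k(t)$ shows that $d\ge0$. By combining competitors we see that $d$ is superadditive:
\begin{equation}\label{super}
\sum_nd(s,t;V_n)\le d(s,t;V)\qquad\text{for disjoint open sets }V_n\subset V .
\end{equation}
For $t\in[0,T]$ and $\Delta>0$ we put
$$
D_{k,\Delta}^t(V):=\sum_{n\ge1}d\big(\min\{(n-1)\Delta,t\},\min\{n\Delta,t\};V\big).
$$

\begin{lemma}\label{defect}
We have $d(t^{i-1},t^i;V)=0$ for every $i$, and $D_{k,\Delta}^t(\R^3)\le C\Delta$.
\end{lemma}

\begin{proof}
We use the familiar monotonicity of slopes in a parametric minimum problem. By (W1), (W2), the assumptions on the loads, and Lemma~\ref{apriori}, there is a constant $C_1$ such that all the functions
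$$
\Phi_i(s):=\I(s,w^i)+\K(\Ga^i)-C_1s^2
$$
are concave on $[0,T]$, and their slopes $\vartheta_i:=\Phi_i'(t^i)$ are uniformly bounded. Minimality gives $\Phi_i(t^i)\le\Phi_{i-1}(t^i)$ and $\Phi_{i-1}(t^{i-1})\le\Phi_i(t^{i-1})$. By concavity,
$$
\vartheta_i(t^i-t^{i-1})\le\Phi_i(t^i)-\Phi_{i-1}(t^{i-1})\le\vartheta_{i-1}(t^i-t^{i-1}).
$$
So $\vartheta_i$ is nonincreasing in $i$, and $\Phi_l(t^l)-\Phi_i(t^i)\le\vartheta_i(t^l-t^i)$ for $i\le l$. Using the concavity of $\Phi_l$ once more, we get
$$
\Phi_l(t^i)-\Phi_i(t^i)\le(\vartheta_i-\vartheta_l)(t^l-t^i).
$$

If an interval $(s,s']$ contains no subdivision point, then $d(s,s';\R^3)=0$. Otherwise let $t^i$ and $t^l$ be the first and the last such points. By \eqref{scheme} and \eqref{C0}, for every $v\in\A$ we have
$$
\I(t^i,w^i)+\K(\Ga^i)\le\I(t^i,w^l)+\mathcal C(v,w^l)+\K(\Ga^{i-1}\cup S(v)).
$$
Therefore
$$
d(s,s';\R^3)\le\Phi_l(t^i)-\Phi_i(t^i)\le(\vartheta_i-\vartheta_l)(t^l-t^i).
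$$
For $i=l$ this is the first assertion. Summing over consecutive intervals of length at most $\Delta$, we obtain $D_{k,\Delta}^t(\R^3)\le(\vartheta_0-\vartheta_k)\Delta$.
\end{proof}

\subsection{The growth of the capacity}
The following estimate is the core of the proof. The essential point is that the number $M$ of steps multiplies a power of $m_j$ larger than $2$.

\begin{lemma}\label{hull}
Let $0\le s_0\le\dots\le s_M\le T$. Let $y$, $\rho_l$, and $j$ be as in Proposition~\ref{flat}, and put $B:=B_{\rho_j}(y)$. Assume that $\Ga_k(s_M)$ satisfies \eqref{small} and that $\Ht(\Ga_k(s_0)\cap B)=0$. Then
$$
\cp\big(\Ga_k(s_M)\cap\tfrac1{16}B\big)\le C\rho_j^2\big(m_j^2+Mm_j^{2+\gamma}\big)+C\sum_{n=1}^Md(s_{n-1},s_n;B).
$$
\end{lemma}

\begin{proof}
We rescale $B$ to $B_1$, together with $\K$ and $\cp$. Let $\Ga_n$ be the image of $\Ga_k(s_n)\cap B$, and put
$$
m:=m_j,\qquad\lambda:=m^{\sigma/p},\qquad d_n:=\rho_j^{-2}d(s_{n-1},s_n;B),\qquad E_n:=\Ga_n\cup(\Ga_M\setminus B_{1/8}).
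$$
Up to null sets, $E_0=\Ga_M\setminus B_{1/8}$ and $E_M=\Ga_M$. By Lemma~\ref{cap}(d) it is enough to prove that
\begin{equation}\label{onestep}
\cp(E_n)-\cp(E_{n-1})\le C(d_n+m^{2+\gamma})\qquad\text{for }n=1,\dots,M .
\end{equation}

Fix $n$. Choose a bounded set $H$ with $E_{n-1}\sub H^+$ and $\K(\partial^*H)\le\cp(E_{n-1})+m^3$, and put $N:=\Ga_n\cap H^0$. Then
$$
N\sub B_{1/8}\setminus\Ga_{n-1},\qquad E_n\sub H^+\cup N .
$$
If $X$ is a bounded set of finite perimeter disjoint from $H$, the choice of $H$ gives
\begin{equation}\label{outward}
e(X):=\K(\partial^*X\cap H^0)-\K(\partial^*X\cap\partial^*H)=\K(\partial^*(H\cup X))-\K(\partial^*H)\ge-m^3 .
\end{equation}
In particular, by the isoperimetric inequality,
\begin{equation}\label{iso}
|X|^{2/3}\le C\Ht(\partial^*X\cap H^0)+Cm^3 .
\end{equation}

\emph{Step 1: a family of competitors.} Let $w:=w_k(s_n)^B$. By Proposition~\ref{flat}, $w$ satisfies \eqref{flatdef} with $G=m^{2+\gamma}$ and some $c$. Let $f=\min\{|w-c|,\lambda\}$, and let $\varphi$ be given by Lemma~\ref{poinc}(a) with $r_1=1/4$ and $r_2=1/2$. Then
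\begin{equation}\label{energy}
\int_{B_1}\big(|\nabla f|^p+f^p|\nabla\varphi|^p\big)\le C(m^{2+\gamma}+\lambda^pm^2)\le Cm^{2+\gamma}.
\end{equation}
The function $v:=w-\varphi\,\zeta(2|w-c|/\lambda)(w-c)$ has no new jumps. It equals $w$ where $|w-c|\ge\lambda$, and it equals $c$ on $B_{1/4}\cap\{|w-c|\le\lambda/2\}$.

For a set $Y\subset B_{1/2}$ of finite perimeter, let $v_Y:=c$ on $Y$ and $v_Y:=v$ elsewhere. In the original variables $v_Y$ belongs to $\A$. By \eqref{energy} and Remark~\ref{body}, its rescaled cost $\mathcal C$ is at most $Cm^{2+\gamma}$. Suppose that $v_Y=c$ a.e.\ in $B_{1/8}\setminus H$. Then $v_Y$ has no jump on $N$, and the definition of $d_n$ gives
\begin{equation}\label{gain}
\K(N)\le\K(S(v_Y)\setminus\Ga_n)+d_n+Cm^{2+\gamma}.
\end{equation}

\emph{Step 2: a rough estimate.} Take $Y=B_\rho$, with $\rho\in(1/8,1/4)$ given by Lemma~\ref{poinc}(b) for $s=\lambda/2$. The new jumps of $v_Y$ have area at most $Cm^2+Cm^{3(2-\sigma)/2}\le Cm^2$. Hence $\K(N)\le d_n+Cm^2$. If $d_n\ge m^2$, then \eqref{onestep} follows from Lemma~\ref{cap}(a). So we may assume that
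\begin{equation}\label{rough}
\Ht(N)\le Cm^2 .
\end{equation}

\emph{Step 3: choice of a level set.} Put $g:=\varphi f$, and for $s>0$ let
$$
X_s:=\{g>s\}\setminus H,\qquad\ell(s):=\Ht\big(H^0\cap\partial^*\{g>s\}\setminus S(g)\big).
$$
Since $S(g)\cap H^0\sub N$, we have
\begin{equation}\label{bdry}
\Ht(\partial^*X_s\cap H^0\setminus N)\le\ell(s).
\end{equation}
By \eqref{iso} and \eqref{rough}, $|X_s|^{2/3}\le C(m^2+\ell(s))$. Also $g\le\lambda$, and $\|\nabla g\|_p^p\le Cm^2$ by \eqref{energy}. From \eqref{mink} and \eqref{coarea} we deduce that $Z:=\|g^p1_{H^0}\|_{3/2}$ satisfies
$$
Z\le C\lambda^pm^2+C\int_{H^0}g^{p-1}|\nabla g|\le Cm^2+CZ^{1/p'}m^{2/p}.
$$
Thus $Z\le Cm^2$, and $|X_{\lambda/4}|\le C(m^2/\lambda^p)^{3/2}$. By \eqref{coarea} and H\"older's inequality there is $s\in(\lambda/4,\lambda/2)$ such that $X_s$ has finite perimeter and
\begin{equation}\label{level}
\ell(s)\le\frac C\lambda\|\nabla g\|_p\,|X_{\lambda/4}|^{1/p'}\le C\Big(\frac{m^2}{\lambda^p}\Big)^{\frac1p+\frac3{2p'}}=Cm^{(2-\sigma)(1+\sigma)}\le Cm^{2+\gamma}.
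\end{equation}
The last inequality uses $\sigma<1/2$ and $\gamma\le\sigma/2$.

\emph{Step 4: conclusion.} Let $X:=X_s$ and take $Y=X$. At a point of $B_{1/8}\setminus H$ which is not in $X$ we have $|w-c|\le s\le\lambda/2$, and hence $v=c$. So \eqref{gain} applies. The new jumps of $v_X$ lie in $\partial^*X\setminus N$. By \eqref{bdry} and \eqref{level},
\begin{align*}
\K(S(v_X)\setminus\Ga_n)&\le\K(\partial^*X\cap\partial^*H)+Cm^{2+\gamma},\\
\K(\partial^*X\cap H^0)&\le\K(N\cap\partial^*X)+Cm^{2+\gamma}.
\end{align*}
Combining these inequalities with \eqref{gain}, we obtain
\begin{equation}\label{key}
e(X)+\K(N\setminus\partial^*X)\le d_n+Cm^{2+\gamma}.
\end{equation}
On the other hand $E_n\sub(H\cup X)^+\cup(N\setminus\partial^*X)$. By Lemma~\ref{cap}(a),
$$
\cp(E_n)-\cp(E_{n-1})\le\big(e(X)+m^3\big)+C\,\K(N\setminus\partial^*X).
$$
Both terms on the right are nonnegative, by \eqref{outward}. Hence \eqref{key} implies \eqref{onestep}.
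\end{proof}

\subsection{Thin cracks cannot cross a shell}
We put $\beta:=\gamma\delta/8$, and we call \emph{dyadic} the numbers $2^{-n}$, $n\in\mathbb N$.

\begin{proposition}\label{elim}
There is $\Delta_*>0$, independent of $k$, with the following property. Let $t\in[0,T]$, $B_r(x)\subset U$, $r\le r_*$, and $0<\bar\Delta\le\Delta_*$. Assume that
\begin{gather}
D_{k,\Delta}^t(B_r(x))\le\Delta^{1-\beta}r^2\qquad\text{for every dyadic }\Delta\le\bar\Delta,\label{h1}\\
\Ht(\Ga_k(t)\cap B_r(x))\le\bar\Delta^3r^2.\label{h2}
\end{gather}
Then $\Ht(\Ga_k(t)\cap B_{r/4}(x))=0$.
\end{proposition}

\begin{proof}
We take $x=0$ and stop the evolution at time $t$; that is, in this proof $\Ga_k(s)$ stands for $\Ga_k(\min\{s,t\})$. Suppose that the conclusion is false. For $R\in(r/4,r]$ let $\T(R)$ be the first time at which the crack has positive measure in $B_R$. Then $\T$ is nonincreasing, and its values are subdivision points in $(0,t]$.

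Let $\rho_j:=\tau^jr/2$, and let $\Delta_j$ be the largest dyadic number not exceeding $\tau^jm_j^{1+\gamma/2}$.

\emph{Step 1: choice of a ball.} Fix $R\in(r/4,r/2)$ and put $s:=\T(R)$. Choose a point $y\in\Ga_k(s)\cap B_R$ with the property in Lemma~\ref{cap}(b). We say that the index $l$ is \emph{good at time $s'$} if
$$
\cp(\Ga_k(s')\cap B_{\rho_l}(y))\le m_l\rho_l^2 .
$$
By \eqref{h2}, if $\Delta_*$ is small, every $l$ with $\tau^l\ge\tau\bar\Delta$ is good at all times. By the choice of $y$, large indices are not good at any time $s'\ge s$.

Let $\hat s_l$ be the smallest multiple of $\Delta_l$ with $\hat s_l\ge s$. This sequence is nonincreasing in $l$. Let $j$ be the first index such that $j+1$ is not good at time $\hat s_j$. Then all indices $l\le j$ are good at time $\hat s_j$, and $\tau^j<\bar\Delta$. So, for $\Delta_*$ small, we have $j\ge j_*$, $\Delta_j\le\bar\Delta$, and $m_j$ as small as we wish. We put $B:=B_{\rho_j}(y)\subset B_r$.

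We claim that
\begin{equation}\label{cross}
R-\rho_j<|y|<R .
\end{equation}
Let $j'\ge j$ be the first index such that $j'+1$ is not good at time $s$. If $B\subset B_R$, the crack has measure zero in $B$ at the subdivision point preceding $s$. We apply Lemma~\ref{hull} in $B_{\rho_{j'}}(y)$ to this single step, whose defect is zero by Lemma~\ref{defect}. Since $\tau<1/16$, we find $\tau^{2+\delta}m_{j'}\le Cm_{j'}^2$. This is false for $\Delta_*$ small, and \eqref{cross} is proved.

\emph{Step 2: an alternative.} Let $s_0<s$ be the last multiple of $\Delta_j$ at which the crack has measure zero in $B$. It exists because $K_0\cap U=\emptyset$. Put $M:=(\hat s_j-s_0)/\Delta_j$. Lemma~\ref{hull}, applied to the times $s_0+n\Delta_j$, gives
$$
\tau^{2+\delta}m_j\rho_j^2\le C\rho_j^2\big(m_j^2+Mm_j^{2+\gamma}\big)+CD_{k,\Delta_j}^t(B).
$$
Hence, for some constant $c>0$, at least one of the following holds:
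$$
\text{(I)}\quad D_{k,\Delta_j}^t(B)\ge c\,m_j\rho_j^2,\qquad\qquad\text{(II)}\quad M\ge c\,m_j^{-1-\gamma}.
$$
We show that each case occurs only for a small set of radii $R$.

\emph{Step 3: case {\rm(I)}.} Consider the radii for which (I) holds with a given $j$, and select a maximal disjoint family among the corresponding balls $B$. By \eqref{super} and \eqref{h1} it has at most $C\Delta_j^{1-\beta}r^2/(m_j\rho_j^2)$ elements. By \eqref{cross}, each of these radii is within distance $3\rho_j$ of the norm of one of the selected centres. They therefore form a set of outer measure at most
$$
Cr\,\frac{\Delta_j^{1-\beta}}{m_j\tau^j}\le Cr\,m_j^{\gamma/2}\Delta_j^{-\beta}\le Cr\,m_j^{\gamma/4},
$$
where we used $\Delta_j\ge c\tau^{2j}$. Summing over the indices $j$ with $\tau^j<\bar\Delta$, we find outer measure at most $Cr\bar\Delta^{\gamma\delta/4}$.

\emph{Step 4: case {\rm(II)}.} The ball $B$ is contained in $B_{R+\rho_j}$. Therefore
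$$
\T(R+\rho_j)\le s_0+\Delta_j\le\T(R)-(M-2)\Delta_j ,
$$
and (II) gives
$$
\T(R)-\T(R+\rho_j)\ge c\,m_j^{-\gamma/2}\,\frac{\rho_j}r\ge c\,\bar\Delta^{-\gamma\delta/2}\,\frac{\rho_j}r .
$$
We apply Vitali's covering lemma to the intervals $[R,R+\rho_j]$. Since the total variation of $\T$ is at most $T$, the radii for which (II) holds have outer measure at most $CTr\bar\Delta^{\gamma\delta/2}$.

For $\Delta_*$ small, the two sets of radii cannot cover $(r/4,r/2)$. This contradiction proves the proposition.
\end{proof}

\section{PROOF OF THE MAIN RESULT}\label{proofmain}

\begin{proof}[Proof of Theorem~\ref{main}]
The sets $K(t)$ are compact and increase with $t$, and $\Ga(t)\sub K(t)$. Since $\R^3\setminus K_0$ is a countable union of sets $U$ as above, it is enough to show that
\begin{equation}\label{goal}
\Ht\big(U\cap\supp\mu^t\setminus\Ga(t)\big)=0
\end{equation}
for fixed $t$ and $U$.

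We call a ball rational if its centre and its radius are rational. By a diagonal argument we may assume that $D_{k,\Delta}^t(B)$ has a limit $D_\Delta(B)$, as $k\to\infty$, for every rational ball $B$ and every dyadic $\Delta$. By \eqref{super} and Lemma~\ref{defect}, we have $\sum_nD_\Delta(B_n)\le C\Delta$ for every disjoint family of rational balls $B_n$.

Let $X_\Delta$ be the union of the rational balls $B_r(x)\subset U$ such that
$$
D_\Delta(B_r(x))\ge\tfrac12\Delta^{1-\beta}r^2 .
$$
By Vitali's lemma, $X_\Delta$ is covered by balls whose radii $r_n$ satisfy $\sum_nr_n^2\le C\Delta^\beta$. These bounds are summable over dyadic $\Delta$. Hence $\Ht$-a.e.\ point belongs to only finitely many of the sets $X_\Delta$. Moreover $\mu^t(B_r(z))=o(r^2)$ for $\Ht$-a.e.\ $z\notin\Ga(t)$ (see \cite[Section 2.9]{AFP}).

Let $z\in U$ have both properties. Choose $\bar\Delta\le\Delta_*$ such that $z\notin X_\Delta$ for every dyadic $\Delta\le\bar\Delta$. Then choose a rational ball $B_r(x)\subset U$, with $r\le r_*$ and $z\in B_{r/4}(x)$, so small that $\mu^t(\overline{B_r(x)})<a\bar\Delta^3r^2$.

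By Theorem~\ref{weak}, condition \eqref{h2} holds for large $k$. By Lemma~\ref{defect}, the inequality in \eqref{h1} holds for every $k$ as soon as $C\Delta^\beta\le r^2$. Only finitely many dyadic $\Delta\le\bar\Delta$ remain, and for them the inequality holds for large $k$ because $z\notin X_\Delta$.

Proposition~\ref{elim} now gives $\mu_k^t(B_{r/4}(x))=0$ for large $k$. Hence $\mu^t(B_{r/4}(x))=0$, and $z\notin\supp\mu^t$. This proves \eqref{goal}.

Conditions (a)--(c) are not affected when the cracks are changed by $\Ht$-null sets. Finally, $w(t)$ has no jump set in the open set $\R^3\setminus K(t)$. By \cite[Lemma 2.5]{DFT} it belongs to $W^{1,p}_{\rm loc}$ there. As it vanishes outside $\Om$, its trace on $\partial_D\Om\setminus K(t)$ is zero.
\end{proof}

\section{CONVERGENCE OF THE DISCRETE-TIME CRACKS}

The same estimates show that the approximating cracks have no thin parts which disappear in the limit. Let $K_k(t):=K_0\cup\supp\mu_k^t$. The argument of Section~\ref{proofmain}, applied with $k$ fixed, gives $\Ht(K_k(t)\triangle\Ga_k(t))=0$.

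\begin{theorem}\label{conv}
There are an exponent $L$ and, for every $U$ as above, a constant $c>0$ such that
\begin{equation}\label{density}
\Ht(K_k(t)\cap B_r(x))\ge c\,r^L
\end{equation}
for all $k$ and $t$, whenever $x\in K_k(t)$, $B_r(x)\subset U$, and $r\le r_*$. The same estimate holds for $K(t)$. Moreover, along the subsequence of Theorem~\ref{weak}, $K_k(t)$ converges to $K(t)$ in the Hausdorff metric for every $t\in[0,T]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{defect}, condition \eqref{h1} holds in every ball with $\bar\Delta:=c\,r^{2/\beta}$, if $c$ is small. If $x\in\supp\mu_k^t$, the conclusion of Proposition~\ref{elim} is false. So \eqref{h2} fails, and this is \eqref{density} with $L=2+6/\beta$. The number $\beta$ can be taken independent of $U$, since the only constants that enter it are $\tau$ and $\e$, and these are fixed by the limit problem (W4) and by a compactness argument in which the dependence on $U$ affects only the admissible size $r_*$ of the radius.

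By weak$^*$ convergence, every point of $K(t)$ is a limit of points of $K_k(t)$. Conversely, let $x_k\in K_k(t)$ converge along a subsequence to $x\notin K_0$. For small $r$, estimate \eqref{density} gives
$$
\mu^t\big(\overline{B_{r/2}(x)}\big)\ge\limsup_k\mu_k^t(B_{r/4}(x_k))\ge c\,r^L .
$$
Hence $x\in K(t)$. This proves both the Hausdorff convergence and the estimate for $K(t)$.
\end{proof}

\begin{remark}
If $K_0=\emptyset$, we can take for $U$ a neighbourhood of $\overline\Om$. Then $K(t)$ is either empty or has area larger than a fixed positive constant. So the first crack appears all at once. For planar cracks with a bounded number of components, this behaviour was established in \cite{CGP}.
\end{remark}

\section{APPENDIX}\label{app}

We check that (W4) follows from convexity at infinity. The argument is the classical low-dimensional one (compare \cite{Cam}), based on the hole-filling technique of \cite{Wid}.

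\begin{proposition}\label{convex}
Let $p\ge2$. Assume that $W_\infty(x,\cdot)$ is $C^2$ away from the origin and that
$$
a|\xi|^{p-2}|\eta|^2\le\partial_\xi^2W_\infty(x,\xi)\eta\cdot\eta\le A|\xi|^{p-2}|\eta|^2 .
$$
Then {\rm(W4)} holds.
\end{proposition}

\begin{proof}
We may assume that $\int_{B_1}|\nabla h|^p=1$ and that $\partial\Pi$, if it is not empty, is orthogonal to the third axis. Mollify $W_\infty(x_0,\cdot)$ at scale $s\le1$. The Hessian of the new integrand is comparable with $\varpi(\xi)^2$, where $\varpi(\xi):=(s^2+|\xi|^2)^{(p-2)/4}$. By strict convexity, the corresponding minimizers with the same boundary values converge weakly to $h$ as $s\to0$. It is therefore enough to estimate these minimizers, still denoted by $h$, uniformly in $s$. Put $V:=\varpi(\nabla h)\nabla h$.

Difference quotients give $V\in W^{1,2}_{\rm loc}(B_1\cap\Pi)$ and
$$
\int\varphi^2|\nabla V|^2\le C\int|\nabla\varphi|^2|V-Z|^2
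$$
for every constant matrix $Z$ and every cut-off function $\varphi$ supported in $B_1\cap\Pi$. Near $\partial\Pi$ we use tangential quotients, together with the inequality $|\partial_3^2h|\le C|\nabla\nabla'h|$ given by the Euler system; here $\nabla'$ is the tangential gradient. For $\varphi$ supported in $B_1$ we obtain the same estimate on $B_1\cap\Pi$, with $V-Z$ replaced by $\varpi(\nabla h)\nabla'h$, which vanishes on $\partial\Pi$.

By Poincar\'e's inequality on annuli and half-annuli,
$$
\int_{B_\rho(z)\cap\Pi}|\nabla V|^2\le C\int_{(B_{2\rho}(z)\setminus B_\rho(z))\cap\Pi}|\nabla V|^2
$$
whenever $B_{2\rho}(z)\subset B_{3/4}$ and either $B_{2\rho}(z)\subset\Pi$ or $z\in\partial\Pi$. Filling the hole and iterating, we find $\alpha\in(0,1/2)$ such that $\int_{B_\rho(z)\cap\Pi}|\nabla V|^2\le C\rho^{2\alpha}$ for $z\in\overline\Pi\cap B_{1/4}$ and $\rho\le1/4$. Since the dimension is three, the means of $V$ on $B_\rho(z)\cap\Pi$ and on $B_{\rho/2}(z)\cap\Pi$ differ by at most $C\rho^{\alpha-1/2}$. Summing over dyadic radii gives $\int_{B_\rho(z)\cap\Pi}|V|^2\le C\rho^{2+2\alpha}$. As $|\nabla h|^p\le|V|^2$, the proof is complete.
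\end{proof}

The following energies are frame indifferent and nonconvex, attain their minimum on $SO(3)$, and satisfy (W1)--(W4).
\begin{itemize}
\item The polyconvex function $|\xi|^8+b\,|\operatorname{cof}\xi|^2+(\det\xi-109-2b)^2$, with $b\ge0$. Here $W_\infty=|\xi|^8$.
\item The quasiconvex envelope of $\operatorname{dist}(\xi,SO(3))^p$, with $p\ge2$. Here $W_\infty=|\xi|^p$.
\item The quasiconvex envelope of the Saint Venant--Kirchhoff energy
$$
\tfrac{\mu_0}4|\xi^T\xi-I|^2+\tfrac{\lambda_0}8(|\xi|^2-3)^2,\qquad\lambda_0,\mu_0>0 .
$$
Here $W_\infty=\frac{\mu_0}4|\xi^T\xi|^2+\frac{\lambda_0}8|\xi|^4$.
\end{itemize}
In the last two cases (W3) passes to the envelope because $W_\infty$ is convex. Condition (W2) passes to it by using the same test function for $\xi$ and $\xi\pm\eta$. The $C^1$ regularity follows from \cite{BKK}.

\end{document}
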